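\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\Cox{\hfill\Box}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\PP{{\cal P}}
\def\II{{\cal I}}
\def\CC{{\cal C}}
\def\FF{{\cal F}}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\e{\varepsilon}
\def\k{\kappa}
\def\s{\sigma}
\def\t{\tau}
\def\o{\omega}
\def\O{\Omega}
\def\phi{\varphi}
\DeclareMathOperator{\maj}{maj}

\begin{document}
\title{A class of probabilistic cellular automata with positive rates and arbitrary macroscopic dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a cellular automaton of range one on $\Z^2$ all of whose small random perturbations are universal: every homeomorphism of a compact metric space is conjugate to their action on some compact set of translation-invariant, spatially ergodic measures. In particular, the density of a fixed set of local states can follow a chaotic orbit exactly and for all times. The same holds in every dimension $d\geq2$. The dimension is optimal, since we also prove that every probabilistic cellular automaton on $\Z$ acts on the translation-invariant measures with zero topological entropy.
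\end{abstract}

\section{Introduction}

A probabilistic cellular automaton (PCA) acts on the translation-invariant measures of an infinite lattice system as a deterministic continuous map. This map is its macroscopic dynamics, since it governs the evolution of spatial averages. Which dynamical systems can occur in it? In a mean-field model the density evolves by a map of an interval, and this map can be chaotic. With short-range interactions and noise, distant regions have to stay coherent without hearing from each other in time, and already oscillations are difficult to produce.

Orbits of period two were found in \cite{DaLoRo02,ChMa11}. Periodic orbits which survive all small perturbations can be built from the automata of Toom \cite{To80} and G\'acs \cite{Ga01}, see \cite{Be90,MaZh21}. Jahnel and K\"ulske obtained a rotating circle of measures, first in continuous time \cite{JaKu14} and then, with an irrational angle, in discrete time \cite{JaKu15}. Their models live on $\Z^3$ and are exponentially localized, but not of finite range. In the introduction of \cite{JaKu15} they ask for an understanding of the possible invariant sets in general, by means of examples as well as restrictions. For noiseless automata on $\Z$, the sets of limit measures that can be reached from a simple initial measure are studied in \cite{HeSa18}; these results concern the limit set and not the motion on it. Among the known restrictions are the stationarity of limit points for one-dimensional systems in continuous time \cite{Mo95,RaVa96}, and the ergodicity of positive-rate systems with a stationary Bernoulli measure \cite{MaTa26}.

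Beyond periodic and quasi-periodic motion lies chaos. Bohr, Grinstein, He and Jayaprakash \cite{Bo87} argued heuristically that in short-range systems chaos remains local and does not show in spatial averages. The simulations of Chat\'e and Manneville \cite{ChMa92} revealed periodic and quasi-periodic averages. We know of no earlier PCA with a proof of macroscopic chaos, and of no theorem which excludes it for all PCA in some dimension.

\medskip
In this paper we answer the question of possible invariant sets, for invertible dynamics, in all dimensions $d\geq2$. Every such system occurs. Moreover they all occur in one and the same strictly local PCA with positive rates, and this property holds on an open set of transition probabilities. In dimension one we prove that macroscopic chaos never occurs.

\subsection{Macroscopic dynamics of lattice models -- Main result}

Let $E$ be a finite set and $\O=E^{\Z^d}$. We denote by $\PP_\theta(\O)$ the translation-invariant probability measures with the weak topology. Its extreme points $\text{ex}\,\PP_\theta(\O)$ are the spatially ergodic measures. All distances on lattices are taken in the maximum norm.

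A {\em PCA of range $R$} is a Markov kernel
$$M(\s,d\eta)=\bigotimes_{x\in\Z^d}p\bigl((\s_{x+u})_{|u|\leq R},d\eta_x\bigr),$$
where $p$ is a probability kernel with values in $E$. It has {\em positive rates} if all entries of $p$ are positive. We write $M\nu$ for the measure $\nu$ after one step and $M\psi$ for the action on functions.

Put $V=\{-1,0,1\}^2$. A map $f:E^V\to E$ is the rule of a deterministic cellular automaton on $\Z^2$. For $d>2$ we let it act separately in each plane $\Z^2\times\{\bar x\}$. A PCA is an {\em $\e$-perturbation of $f$} if $p$ always gives probability at least $1-\e$ to the value prescribed by $f$. The remaining probability may depend on the neighborhood in any way. Thus the $\e$-perturbations of range $R$ contain a non-empty open set of PCA with positive rates.

A measure $\nu$ is an {\em $\e$-corruption} of $\mu$ if there is a coupling of $\s\sim\mu$ and $\tilde\s\sim\nu$ in which $\s$ and $\tilde\s$ agree outside a Bernoulli set of density $\e$ that is independent of $\s$. The values of $\tilde\s$ on this set are arbitrary.

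\begin{thm}\label{Main}
There are a finite set $E$, a rule $f:E^V\to E$ and a single-site observable $\psi:E\to\{0,1\}$ such that for all $d\geq2$, $R\geq1$ and $0<\d<1/2$ there is an $\e>0$ with the following property.

Let $M$ be any $\e$-perturbation of $f$ of range $R$ on $\Z^d$. Let $T$ be any homeomorphism of a compact metric space $Y$, and let $\phi:Y\to[\d,1-\d]$ be continuous. Then there are measures $\mu_y\in\text{\rm ex}\,\PP_\theta(\O)$, $y\in Y$, such that:
\begin{enumerate}
\item The map $y\mapsto\mu_y$ is a homeomorphism onto its image $\II$, and it conjugates $T$ to the stochastic dynamics,
$$M\mu_y=\mu_{Ty}\qquad\text{for all }y\in Y.$$
\item The density of $\psi$ is the prescribed function, $\mu_y(\psi)=\phi(y)$.
\item If $\nu$ is an $\e$-corruption of $\mu_y$, then $M^t\nu-\mu_{T^ty}\to0$ on local functions as $t\to\infty$.
\end{enumerate}
\end{thm}

Note that $M$ is fixed before $(Y,T)$ is chosen. Let us give two examples.

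Take for $T$ the shift on $[\d,1-\d]^\Z$ and for $\phi$ the zeroth coordinate. Then for {\em every} sequence $(m_t)$ in $[\d,1-\d]$ there is an ergodic $\nu$ with $(M^t\nu)(\psi)=m_t$ for all $t\geq0$. By the ergodic theorem $m_t$ is almost surely the spatial average of $\psi$ at time $t$, so the motion is seen in a single run of the process. The sequence may for instance be a chaotic orbit of a logistic map. In particular $M$ has infinite topological entropy on $\PP_\theta(\O)$.

Take for $T$ the rotation of the circle by an angle $\vartheta\notin\pi\Z$ and $\phi(y)=\frac12+\frac14\cos y$. An affine image of the local observable $(\psi,M\psi)$ then has expectation $(\cos y,\sin y)$ under $\mu_y$. This is the conjugacy of \cite{JaKu15}, now for all these angles at once.

Let us also say what is not claimed. The set $E$ is very large. The measures $\mu_y$ are ergodic but not mixing under translations, and we do not assert that they attract product measures. The future of an orbit is stored in the initial configuration at larger and larger scales. Some storage of this kind is forced by the finite speed of propagation, as the proof of the next theorem shows.

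\subsection{Comparison with one-dimensional dynamics}

A noisy automaton on $\Z$ can remember and compute reliably \cite{Ga86,Ga01}, so one might expect Theorem \ref{Main} to extend to $d=1$. It does not, even without noise.

\begin{thm}\label{OneD}
Let $M$ be any PCA of finite range on $\O=E^\Z$, with or without positive rates. Then the map $M:\PP_\theta(\O)\to\PP_\theta(\O)$ has zero topological entropy.
\end{thm}

Hence macroscopic chaos, in the sense of positive entropy, is possible for PCA on $\Z^d$ if and only if $d\geq2$. The entropy in Theorem \ref{OneD} is not the usual entropy of a cellular automaton acting on configurations, which is positive already for the shift. Translation invariance is essential, since it requires the same new information to appear everywhere at the same time.

\subsection{Ideas of the proof}

A. Under chaotic dynamics a box of side $L$ must carry an amount of information of order at least $L$ about the macroscopic state, since it determines what happens at its center for a time of order $L$. On the other hand, information which is shared by all boxes can only be of order $o(L^d)$. This is contradictory for $d=1$, and it leaves room for $d=2$.

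B. In Section \ref{Model} we use this room. Blocks of sites simulate the sites of a second copy of the automaton, whose blocks simulate a third copy, and so on. Each level hands one bit per step down to all sites of the level below. The simulation is done by a fixed circuit without a clock. One simulated step takes a time $D$, but a new one begins at every instant. So $D$ simulated histories are interleaved, and the rate of information flow does not decrease with the level. We also run two such circuits side by side. The number of bit streams then doubles at each level, which lets us transmit real numbers.

C. In Section \ref{Faults} we show that a sparse set of faults only does local damage. The class of sparse sets is chosen to be invariant under the passage to the next level.

D. In Section \ref{Noise} we deduce that the noisy process is a function of the noise and of the noiseless trajectory in a finite random window. This gives ergodic measures which depend continuously and injectively on the transmitted signal. In Section \ref{Final} a contraction argument removes the bias which the noise causes in the density.

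\medskip
Several tools come from earlier work. Self-simulation against noise is due to G\'acs \cite{Ga86}, who combined it with Toom's rule in two dimensions in \cite{Ga89}. A recent version, with a program field protected by Toom's rule, is in \cite{DuStTr26}. In these constructions the levels are driven by clocks which become slower with the level. The stacking method of G\'acs and Reif \cite{GaRe88}, used recently in \cite{MiTa26}, has no slowdown but costs two dimensions. Tripling a circuit goes back to von Neumann \cite{Ne56}, and the H-tree is a standard device for distributing a signal with equal delays \cite{FiKu85}. Lemma \ref{Toom} is a multi-scale form of Toom's theorem, compare \cite{GaRe88,BrGr91}. The decomposition of the noise in Lemma \ref{Islands} follows \cite{Ga86,DuRoSh12}. We prove all these statements in the form in which we need them.

\section{Deterministic model and reference trajectories}\label{Model}

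In this section and the next one $d=2$. Let $q$ be an even integer and put
$$Q=2^q,\qquad S=\sqrt Q,\qquad D=6Q.$$
We will require finitely many times that $q$ is large, and then keep it fixed.

\subsection{The updating rule}

The local state space is
$$E=(\Z/Q\Z)^2\times\{0,1\}^q\times\{0,1\}^q,$$
which we identify with $\{0,1\}^{4q}$. The components of a state $(a,\pi,w)$ are called {\em address}, {\em program} and {\em memory}. The observable $\psi$ is the first bit of the memory.

Fix a universal Turing machine with polynomial overhead whose programs may be padded with zeros. Run it with program $\pi$ on the input $(a,(w_u)_{u\in V})$. If it halts within $2^{\lfloor\sqrt q\rfloor}$ steps with an output in $\{0,1\}^q$, call this output $G(\pi;a,(w_u)_{u\in V})$. Otherwise let $G$ be the zero word. Let $\maj$ return a value which occurs at least twice among its three arguments, and the first argument if there is none. With $e_1,e_2$ the unit vectors, the rule is
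\begin{equation*}
\begin{split}
f\bigl((a_u,\pi_u,w_u)_{u\in V}\bigr)=\Bigl(&\maj(a_0,a_{e_1}-e_1,a_{e_2}-e_2),\ \maj(\pi_0,\pi_{e_1},\pi_{e_2}),\\
&G\bigl(\pi_0;a_0,(w_u)_{u\in V}\bigr)\Bigr).
\end{split}
\end{equation*}
In words, address and program follow Toom's rule, and the memory is updated by the program. This completes the definition of the automaton. Our next task is to find a good program.

\subsection{The network}

We describe a $Q$-periodic network of {\em nodes} placed at the sites of $\Z^2$. At each time step every node computes a new value from the previous values of some nodes at distance at most one. The squares $QX+[0,Q)^2$, $X\in\Z^2$, are called {\em colonies}, and $QX$ is the {\em corner} of colony $X$. Every node belongs to a colony $X$, although it may be placed outside it, and to a {\em track} $\k\in\{0,1\}$. For $i=1,2,3$ let $J_i=[iQ/4,iQ/4+S]$. The {\em row band} $i$ consists of the sites with $x_2\bmod Q\in J_i$, and the {\em column band} $i$ of those with $x_1\bmod Q\in J_i$.

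\medskip
\textit{Processors: }There is a one-tape Turing machine, independent of $q$, which does the following in $2^{O(\sqrt q)}$ steps. It starts on an end marker in cell $0$ and finds $27$ words $\s_{u,i}\in E$, $u\in V$, $i=1,2,3$, in the cells $1,\dots,108q$. It forms the bitwise majorities $\s_u$ of $\s_{u,1},\s_{u,2},\s_{u,3}$, writes $f((\s_u)_{u\in V})$ into the cells $1,\dots,4q$, returns to cell $0$ and rests. For large $q$ it needs fewer than $S$ steps and cells. Let $\Gamma\supset\{0,1\}$ be the finite set of possible contents of a cell, including the state of the head if it is present. All nodes take values in $\Gamma$. Whenever a value is read as a bit, everything except $1$ counts as $0$.

A {\em processor} is the space-time diagram of this machine. It has nodes $(l,h)$, $0\leq l,h\leq S$, representing cell $l$ at step $h$. For $h\geq1$ the node $(l,h)$ applies the transition rule to the nodes $(l-1,h-1)$, $(l,h-1)$, $(l+1,h-1)$, where missing nodes count as blank and impossible triples give a blank. The nodes $(l,0)$ with $1\leq l\leq108q$ are the {\em inputs}. The other nodes $(l,0)$ produce the constant initial content of their cell. The nodes $(l,S)$ with $1\leq l\leq4q$ form the {\em port}, which shows a word in $E$. Each colony $X$ has three processors $i=1,2,3$ on each track, with node $(l,h)$ placed at $QX+(iQ/4+l,iQ/4+h)$.

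\medskip
\textit{Wires: }A {\em wire} is a chain of nodes, each of which copies the bit of its predecessor. For all $\k,i,j,u,l$, a wire with $D-S$ nodes reads bit $l$ of the port of processor $i$ in colony $X+u$. Its last node is the input of processor $j$ in colony $X$ which is reserved for bit $l$ of $\s_{u,i}$. Both processors and the wire are on track $\k$, and the wire belongs to $X$.

The route is as follows. From the port it descends to the position of the node $(l,l)$ of the source. It runs east along this row, turns, and runs west along the same row to the column of its target. Then it runs vertically to the target. Without a detour fewer than $4Q$ steps are needed. Hence the turning point, and if necessary one pause at it, can be chosen to give exactly $D-S$ steps. We record that
\begin{equation}\label{Bands}
\begin{split}
&\text{processor $i$ lies in (row band $i$)}\cap\text{(column band $i$)},\\
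&\text{a wire from $i$ to $j$ lies in (row band $i$)}\cup\text{(column band $j$)}.
\end{split}
\end{equation}
The nodes introduced so far are called {\em computing nodes}.

\medskip
\textit{Broadcast: }On each track, one more wire reads the bit $\psi$ from the port of processor $1$ of colony $X$. It is routed in the same manner, has $D-Q+1$ nodes, and ends at the center of the colony. There it feeds a tree of copying nodes, the H-tree. From the center of a dyadic square of side $2^k\geq4$ this tree runs $2^{k-2}$ steps to the left and to the right, and from both ends $2^{k-2}$ steps up and down, to the centers of the four subsquares. It uses no site twice. Its leaves are the sites of the colony with two odd coordinates, all at depth $2+4+\dots+Q/2=Q-2$. Finally, the site $QX+a$ has one {\em display node}. It belongs to the track $a_1\bmod2$ and copies the leaf of this track at $QX+2\lfloor a/2\rfloor+(1,1)$. The nodes of this paragraph are the {\em broadcast nodes} of colony $X$.

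\medskip
All nodes of a colony lie within distance $7Q$ of its corner. Every node $v$ has a {\em depth} $|v|\in\{1,\dots,D\}$. The first node of a wire has depth one and lies in a band. The processor node $(l,h)$ has depth $D-S+h$, and display nodes have depth $D$. A node of depth larger than one only reads nodes of depth $|v|-1$ of its own colony and track.

Consequently, the value of a node $v$ of colony $X$ at time $t$ is determined by the ports of its track in the colonies $X+V$ at time $t-|v|$. We call this value $\Psi_v((\s_u)_{u\in V})$ if, for each $u$, all three of these ports in $X+u$ show $\s_u$. For port nodes the $\Psi_v$ are the bits of $f$. For broadcast nodes $\Psi_v=\psi(\s_0)$.

\begin{lem}\label{Program}
Each site carries at most $c$ nodes, where $c$ does not depend on $q$. For large $q$ their values can be coded in the memory, with the display node in the first bit, and there is a program $\pi_*$ such that $G(\pi_*;a,\cdot)$ performs the network update at the sites congruent to $a$.
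\end{lem}

\textbf{Proof: }Processors, H-trees and displays put at most five nodes on a site. A straight leg of a wire has at most $6Q$ steps, so it visits a given class modulo $Q$ a bounded number of times. For fixed $(\k,i,j,u)$, corresponding legs of the wires $l=1,\dots,4q$ lie in different rows, or in different columns, modulo $Q$. This gives the bound $c$.

Name the nodes of a colony by their type, their indices and their position in the wire, tree or processor. At a given site, store the display bit first and then the other values in the order of their names, in blocks of fixed length followed by zeros. When reading a memory, treat an invalid block as $0$ and ignore the unused bits.

Given $a$, the nodes at $a$ can be listed in time polynomial in $q$, together with the names and relative positions of the nodes they read. Indeed, there are $O(q)$ wires with four legs each, whose endpoints are explicit integers with $O(q)$ digits, and the H-tree is inspected by descending through at most $q$ dyadic squares. The node functions are finite tables independent of $q$. So a single program, which reads $q$ from the length of its input, computes the update in polynomial time. For large $q$ it has at most $q$ bits, and the universal machine runs it within $2^{\lfloor\sqrt q\rfloor}$ steps.
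$\Cox$

\bigskip
There is no circularity here. We first defined $f$ for all $q$, then the machine which computes $f$, then the network and $\pi_*$, and $q$ is chosen last.

\subsection{The reference trajectories}

The positions of the colonies on all levels are described by an element $g$ of the compact group $\G$ of pairs of $2$-adic integers, which contains $\Z^2$ as a dense subgroup. Write $g=\sum_{k\geq0}g_kQ^k$ with digits $g_k\in\{0,\dots,Q-1\}^2$, and put $g'=(g-g_0)/Q$. Under the Haar measure the digits are independent and uniform. Let $\G_*$ be the set of $g$ with infinitely many digits equal to $(1,1)$. It has full measure and is invariant under $g\mapsto g'$. It is also invariant under $g\mapsto g+x$ for $x\in\Z^2$, since such a digit stops the carries.

Given $g$, we shift the network so that the origin has address $g_0$. The corner of colony $X$ is then $QX-g_0$, and $(g+x)'=g'+X$ for the sites $x$ of this colony. For a configuration $\s$ let $\Phi_g^\k(\s)$ be the configuration whose value at $X$ is the bitwise majority of the three ports of colony $X$ on track $\k$.

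Let $\k(g)$ be the parity of the first coordinate of $g_0$, and define $\o:\G\to[0,1]$ by
$$\o(g)=\tfrac12\bigl(\k(g)+\o(g')\bigr).$$
Under the Haar measure $\o(g)$ is uniformly distributed. A {\em signal} is a Borel function $s:[0,1]\times\Z\to\{0,1\}$. For $\k\in\{0,1\}$ and $r\in\Z$ we put
$$(\t s)(\o,t)=s(\o,t+1),\qquad s^{\k,r}(\o,m)=s\Bigl(\frac{\k+\o}2,\,r+D+Dm\Bigr).$$
Then $(\t^ts)^{\k,r}=s^{\k,r+t}$ and $\t^ms^{\k,r}=s^{\k,r+Dm}$. We also write
$$\|s-\tilde s\|=\sup_t\int_0^1|s(\o,t)-\tilde s(\o,t)|\,d\o .$$

For $g\in\G_*$ we define a state $\Xi(g,s)\in E$ by recursion. Its address is $g_0$ and its program is $\pi_*$. A node $v$ at the origin which belongs to colony $X$ and track $\k$ gets the value
\begin{equation}\label{Recursion}
\begin{cases}
\Psi_v\bigl((\Xi(g'+X+u,s^{\k,-|v|}))_{u\in V}\bigr)&\text{if $v$ is a computing node,}\\
s^{\k,-|v|}(\o(g'+X),0)&\text{if $v$ is a broadcast node.}
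\end{cases}
\end{equation}
Here $|X|\leq8$. To see that the recursion terminates, say that $g$ {\em calls} $g'+X$ if $|X|\leq9$ and the address $g_0$ lies in a band. By \eqref{Bands}, the definition only refers to elements called by $g$. After $k$ calls we arrive at $\sum_{i\geq0}g_{k+i}Q^i+X_k$ with $|X_k|\leq10$, by induction on $k$. If $g_k=(1,1)$, the lowest digit of this element lies in no band, and there is no further call. Thus the chains of calls from $g$ have bounded length, and we can argue by induction on this bound. In particular $\Xi(g,s)$ is well defined and Borel in $g$.

The {\em reference trajectory} is
$$\xi^{g,s}(x,t)=\Xi(g+x,\t^ts),\qquad(x,t)\in\Z^2\times\Z.$$
A subscript $t$ will denote the configuration at time $t$.

\begin{prop}\label{Reference}
Let $g\in\G_*$ and let $s,\tilde s$ be signals.
\begin{enumerate}
\item $\psi(\xi^{g,s}(x,t))=s(\o(g+x),t)$.
\item $\xi^{g,s}$ is a trajectory of $f$, and $\Phi^\k_g(\xi^{g,s}_{r+Dm})=\xi_m^{g',s^{\k,r}}$ for all $\k,r,m$.
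\item $\Xi(g,s)$ depends on $s$ only through the values $s(\o(g+x),t)$, with $(x,t)$ in a finite set determined by $g$.
\item If $g$ is Haar distributed, then $\P(\Xi(g,s)\neq\Xi(g,\tilde s))\leq4c\|s-\tilde s\|$.
\end{enumerate}
\end{prop}

\textbf{Proof: }The display node at the origin has colony $0$, track $\k(g)$ and depth $D$. Its value is $s^{\k(g),-D}(\o(g'),0)=s(\o(g),0)$, which proves part 1. It follows that the first line of \eqref{Recursion} is valid for broadcast nodes as well. Hence in $\xi^{g,s}$ every node $v$ of colony $X$ and track $\k$ has at time $t$ the value
\begin{equation}\label{Values}
\Psi_v\bigl((\Xi(g'+X+u,s^{\k,t-|v|}))_{u\in V}\bigr).
\end{equation}

For part 2 we have to show
\begin{equation}\label{Exact}
\Xi(g,s)=f\bigl((\Xi(g+u,\t^{-1}s))_{u\in V}\bigr).
\end{equation}
This is clear for the address and the program. By Lemma \ref{Program} it remains to check that the nodes at the origin follow the network update at time $0$. For nodes of depth larger than one this follows from \eqref{Values} and the definition of $\Psi_v$. A node of depth one reads a port of some colony $\tilde X$. By \eqref{Values} its value is a bit of $\Xi(g'+\tilde X,s^{\k,-1})$, while at time $-1$ the port shows $f((\Xi(g'+\tilde X+u,\t^{-1}s^{\k,-1}))_{u\in V})$. So we need \eqref{Exact} for $g'+\tilde X$. Nodes of depth one lie in bands, so this element is called by $g$, and \eqref{Exact} follows by induction. Now \eqref{Values} and \eqref{Exact} say that at time $t$ all three ports of colony $X$ on track $\k$ show $\Xi(g'+X,s^{\k,t})$. This is the second claim of part 2.

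Part 3 follows by the same induction, because $s^{\k,r}(\o(g'+X),m)=s(\o(g+x),r+D+Dm)$ for any site $x$ of colony $X$ with $\k(g+x)=\k$.

For part 4 let $\gamma(b)$ be the supremum of the probability in question over all pairs with $\|s-\tilde s\|\leq b$. For such a pair $\|s^{\k,r}-\tilde s^{\k,r}\|\leq2b$. Given $g_0$, the elements $g'+X$ are Haar distributed. Computing nodes are present only if $g_0$ lies in a band, which has probability at most $6(S+1)/Q$. So \eqref{Recursion} gives, for large $q$,
$$\gamma(b)\leq2cb+9c\,\frac{6(S+1)}Q\,\gamma(2b)\leq2cb+\tfrac14\gamma(2b).$$
Iterating and using $\gamma\leq1$ we get $\gamma(b)\leq4cb$.
$\Cox$

\section{Sparse faults and renormalization}\label{Faults}

This section is deterministic. A {\em history} is any map $\eta:\Z^2\times\Z\to E$. It has a {\em fault} at $(x,t)$ if $\eta(x,t)\neq f((\eta(x+u,t-1))_{u\in V})$. Given $(g,s)$, it has an {\em error} at $(x,t)$ if $\eta(x,t)\neq\xi^{g,s}(x,t)$. We want to bound the errors in terms of the faults.

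Write $B(C,r)$ for the union of the closed balls of radius $r$ around the points of $C$. A set is {\em $\b$-separated} if its points have mutual distances at least $\b$. Put
$$\lambda=Q/32,\qquad\a_k=40\lambda^k,\qquad\b_k=D^{k+2}.$$
For large $q$ we have $S\geq1200$ and
\begin{equation}\label{Scales}
\sum_{l<k}\a_l\leq10^{-3}\a_k,\qquad\sum_{l\geq0}\frac{\a_l}{\b_l}\leq10^{-4},\qquad D\leq\lambda^{11/10}.
\end{equation}
A {\em sparse family} is a sequence $\CC=(C_k)_{k\geq0}$ of possibly empty subsets of $\R^3$ such that $C_k$ is $\b_k$-separated. It {\em covers} the subsets of $\bigcup_kB(C_k,\a_k)$. A history is {\em admissible for $(g,s,\CC)$} if $\CC$ covers its faults and if there is a $t_0$ such that it has no errors at times $t\leq t_0$.

An {\em $R$-path} is a sequence of space-time lattice points in which each step decreases the time by one and changes the site by at most $R$. We use the following count, which is valid in every dimension. If $C$ is $\b$-separated and $1\leq r\leq\b/4$, then among the $n$ points of an $R$-path at most
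\begin{equation}\label{Count}
3r(1+2Rn/\b)
\end{equation}
lie in $B(C,r)$. Indeed, one ball contains at most $2r+1$ of them, and the passage between two balls takes at least $\b/(2R)$ steps.

\medskip
We begin with addresses and programs. The {\em predecessors} of $z\in\Z^3$ are $z+(0,0,-1)$, $z+(1,0,-1)$ and $z+(0,1,-1)$. For $\FF\subset\Z^3$ let $W(\FF)$ be the smallest set which contains $\FF$ and contains a point whenever it contains two of its predecessors.

\begin{lem}\label{Toom}
If $\FF$ is bounded below in time and covered by a sparse family $\CC$, then $W(\FF)\subset\bigcup_kB(C_k,14\a_k)$.
\end{lem}

\textbf{Proof: }Let $W_k=W(\FF\cap\bigcup_{l\leq k}B(C_l,\a_l))$ and $W_{-1}=\emptyset$. These sets increase to $W(\FF)$. We show by induction on $k$ that $\Delta=W_k\setminus W_{k-1}$ lies in $B(C_k,14\a_k)$. Suppose not, and let $z$ be a counterexample with the smallest time coordinate.

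A point of $\Delta$ outside $B(C_k,\a_k)$ has at least two predecessors in $W_k$ and at most one in $W_{k-1}$. So it has a predecessor in $\Delta$. Call it {\em free} if it has no predecessor in $W_{k-1}$, in which case it has two in $\Delta$. Consider the linear forms
$$\chi_1=-3x_1-t,\qquad\chi_2=-3x_2-t,\qquad\chi_3=3x_1+3x_2+2t,$$
whose sum is zero. Each of them increases by $1$ along two of the three steps to a predecessor, and decreases by $2$ along the third. For $i=1,2,3$ follow predecessors in $\Delta$, starting from $z$, until a point $z_i\in B(C_k,\a_k)$ is reached. At free points choose a step which increases $\chi_i$. The path ends after a finite number $n_i\geq1$ of steps, because $\Delta$ is bounded below in time.

By the induction hypothesis the points which are not free lie in $\bigcup_{l<k}B(C_l,15\a_l)$. Hence \eqref{Count} and \eqref{Scales} give
$$\chi_i(z_i-z)\geq n_i-3\sum_{l<k}45\a_l(1+2n_i/\b_l)\geq n_i/2-\a_k.$$
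By the choice of $z$, all points of the three paths except $z$ lie in $B(C_k,14\a_k)$. They are connected by steps of length one, and the balls are more than one apart. So they lie in a single ball, with center $\bar z$ say, and $|z_i-\bar z|\leq\a_k$. Therefore
$$\sum_i(n_i/2-\a_k)\leq\sum_i\chi_i(z_i-z)=\sum_i\chi_i(z_i-\bar z)\leq16\a_k.$$
Some $n_i$ is thus at most $13\a_k$, and $|z-\bar z|\leq14\a_k$. This is a contradiction.
$\Cox$

\bigskip
Fix $g$. Call $(x,t)$ {\em regular} for $\eta$ if $\eta(x,t)$ has the address $g+x\bmod Q$, the program $\pi_*$, and the memory which the network update at $x$ produces from $\eta_{t-1}$. Let $\eta$ be admissible, with set of faults $\FF$. By induction on time, address and program are correct outside $W(\FF)$. So $(x,t)$ is regular unless $(x,t)$ or $(x,t-1)$ lies in $W(\FF)$. By Lemma \ref{Toom},
\begin{equation}\label{Irregular}
\text{all irregular points lie in }\bigcup_kB(C_k,15\a_k).
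\end{equation}
The balls with $k=0$ have diameter $1200$. The next lemma shows that the simulation tolerates one of them.

\begin{lem}\label{Burst}
Suppose that the set $K$ of irregular points within distance $3D$ of $(QX-g_0,t)$ has diameter at most $1200$. Then, for both tracks,
$$\Phi^\k_g(\eta_t)(X)=f\bigl((\Phi^\k_g(\eta_{t-D})(X+u))_{u\in V}\bigr).$$
\end{lem}

\textbf{Proof: }We only use nodes of the colonies $X+V$ at times in $[t-2D,t]$, and these are within the stated distance. If $K$ has no point with time in $(t-D,t]$, all three processors of $X$ produce the right-hand side.

Otherwise all points of $K$ have times larger than $t-D-1200$. Bands with different indices are far apart. So there are $i$ and $j$ such that $K$ meets no row band other than $i$ and no column band other than $j$.

Consider the words shown at time $t-D$ by the two processors $i'\neq i$ of a colony $X+u$. Their inputs traveled through the wires at times up to $t-D-S$, hence before $K$. The processors themselves avoid $K$ by \eqref{Bands}. So both words are the correct result of the same computation on the ports at time $t-2D$. They agree, and therefore they equal the majority $\Phi^\k_g(\eta_{t-D})(X+u)$.

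Now let $j'\neq j$. By \eqref{Bands}, the wires from these two processors to processor $j'$ of $X$ avoid $K$, and so does processor $j'$ including its inputs. For every $u$ it thus receives three binary words, two of which equal $\Phi^\k_g(\eta_{t-D})(X+u)$. Hence two of the three ports of $X$ show the right-hand side at time $t$.
$\Cox$

\bigskip
For $\k\in\{0,1\}$ and $r\in\Z$ we define the {\em simulated history} and the associated change of coordinates by
$$\eta^{\k,r}_m=\Phi^\k_g(\eta_{r+Dm}),\qquad A_r(X,m)=(QX-g_0,\,r+Dm).$$
The affine map $A_r$ of $\R^3$ stretches distances by a factor between $Q$ and $D$.

\begin{lem}\label{Renormalization}
If $\eta$ is admissible for $(g,s,\CC)$, then $\CC'=(A_r^{-1}C_{k+1})_{k\geq0}$ is a sparse family, and $\eta^{\k,r}$ is admissible for $(g',s^{\k,r},\CC')$.
\end{lem}

\textbf{Proof: }The family $\CC'$ is sparse because $\b_{k+1}/D=\b_k$. By Proposition \ref{Reference} the history $\eta^{\k,r}$ has no errors at early times. Suppose that it has a fault at $(X,m)$. The ball of radius $3D$ around $A_r(X,m)$ meets at most one ball of $B(C_0,15\a_0)$, since $\b_0>6D+1200$. By \eqref{Irregular} and Lemma \ref{Burst} it must therefore meet $B(C_{k+1},15\a_{k+1})$ for some $k\geq0$. The distance from $(X,m)$ to $A_r^{-1}C_{k+1}$ is then at most
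$$(3D+15\a_{k+1})/Q=18+\tfrac{15}{32}\a_k\leq\a_k,$$
as required.
$\Cox$

\bigskip
We can now prove the main estimate. An error is either close to an irregular point, or it is inherited from an earlier error on the next level.

\begin{thm}\label{Stability}
If $\eta$ is admissible for $(g,s,\CC)$, then all its errors lie in $\bigcup_kB(C_k,\b_k)$.
\end{thm}

\textbf{Proof: }Suppose that there are no errors up to time $t_0$, and let $z=(x,t)$ be an error. We show that $z\in\bigcup_kB(C_k,\b_k-4)$. The proof is by induction on $t-t_0$, simultaneously for all $g,s,\CC,\eta$ and $t_0$. For $t-t_0\leq0$ there is nothing to prove.

If there is an irregular point within distance $3D$ of $z$, the claim follows from \eqref{Irregular}, since $15\a_k+3D\leq\b_k-4$.

Otherwise $z$ is regular, so some node $v$ at $x$ has a wrong value. Let $X$ and $\k$ be its colony and track, and put $r=t-|v|-D$. The nodes of the colonies $X+V$ lie within distance $15Q\leq3D$ of $x$, so they follow the network update during $(r,t]$. At time $r+D$ the three ports of $X+u$ therefore all show
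$$\s_u=f\bigl((\Phi^\k_g(\eta_r)(X+u+u'))_{u'\in V}\bigr),$$
and the value of $v$ at time $t$ is $\Psi_v((\s_u)_{u\in V})$. The same formulas hold for $\xi^{g,s}$. Hence $\Phi^\k_g(\eta_r)$ and $\Phi^\k_g(\xi^{g,s}_r)$ differ at some $\tilde X$ with $|\tilde X-X|\leq2$. In particular $t_0<r<t$.

Thus $(\tilde X,0)$ is an error of $\eta^{\k,r}$, and $|A_r(\tilde X,0)-z|\leq3D$. This history has no errors up to time $t_0-r$, and $r-t_0<t-t_0$. By Lemma \ref{Renormalization} and the induction hypothesis, $(\tilde X,0)$ is within distance $\b_k-4$ of $A_r^{-1}C_{k+1}$ for some $k$. So the distance from $z$ to $C_{k+1}$ is at most $D(\b_k-4)+3D\leq\b_{k+1}-4$.
$\Cox$

\section{Random faults and ergodic states}\label{Noise}

From now on $q$ is fixed, and $d\geq2$ and $R\geq1$ are arbitrary. Constants $c_1,c_2$ and the meaning of ``small $\e$'' depend only on $d$ and $R$. A {\em sheet} is a subset $\Z^2\times\{\bar x\}\times\Z$ of the space-time lattice $\Z^{d+1}$, identified with $\Z^3$. We first show that independent faults are sparse, and that the region where Theorem \ref{Stability} allows errors contains no long paths.

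\begin{lem}\label{Islands}
Let $N\subset\Z^{d+1}$ be a Bernoulli set of density at most $2\e$, with $\e$ small. There is a set $Z\subset\Z^{d+1}$, which is a translation-covariant function of $N$, with the following properties.
\begin{enumerate}
\item Almost surely, in every sheet $N$ is covered by a sparse family $\CC$ such that the lattice points of $\bigcup_kB(C_k,\b_k)$ belong to $Z$.
\item Let $\zeta$ be the supremum of the number of points of an $R$-path in $Z$ which starts at the origin, with $\zeta=0$ if $0\notin Z$. Then $\E\zeta^d\leq c_1\e$.
\end{enumerate}
\end{lem}

\textbf{Proof: }Put $\ell_{j+1}=\ell_j^{3/2}$ and $\rho_j=\ell_j^{5/4}$. All inequalities between scales below hold if $\ell_0$ is large in terms of $R$ and $q$.

\textbf{Step 1: }We decompose $N$. Let $N_0=N$ and
$$N_{j+1}=\{z\in N_j:\ \ell_j<|z-\tilde z|\leq\ell_{j+1}/10\text{ for some }\tilde z\in N_j\}.$$
The event $\{z\in N_j\}$ depends only on $N$ within distance $(\ell_1+\dots+\ell_j)/10\leq\ell_j/5$ of $z$. Two such events at distance more than $\ell_j$ are independent. So $p_j=\P(0\in N_j)$ satisfies $p_{j+1}\leq\ell_{j+1}^{d+1}p_j^2$, and $\bar p_j=\ell_j^{4(d+1)}p_j$ satisfies
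$$\bar p_{j+1}\leq\ell_j^{15(d+1)/2}p_j^2\leq\bar p_j^2.$$
For small $\e$ we have $\bar p_0\leq1/2$, and then $\sum_j\bar p_j\leq2\bar p_0\leq c_1\e$. In particular $N$ is almost surely the union of the sets $I_j=N_j\setminus N_{j+1}$. We define
$$Z=\Z^{d+1}\cap\bigcup_jB(I_j,\rho_j).$$
Two points of $I_j$ have distance at most $\ell_j$ or more than $\ell_{j+1}/10$. Given $I\subset I_j$, take a maximal subset $C\subset I$ with mutual distances larger than $\ell_j$, and call it a {\em net} of $I$. It is $\ell_{j+1}/10$-separated, and $I\subset B(C,\ell_j)$.

\textbf{Step 2: }We prove part 1. Let $k_j\geq1$ be the least $k$ with $\a_k\geq\ell_j$. Since $\a_{k_j}<\lambda\ell_j\leq\ell_{j+1}$, the $k_j$ are distinct. By \eqref{Scales},
$$\b_{k_j}=D^3D^{k_j-1}\leq D^3\ell_j^{11/10}\leq\rho_j\leq\ell_{j+1}/10.$$
So we can take for $C_{k_j}$ a net of the part of $I_j$ in the sheet, and leave all other $C_k$ empty.

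\textbf{Step 3: }We prove part 2. Let $O_j$ be the event that $N_j$ has a point within distance $2R\rho_j$ of the origin. If no $O_j$ occurs, then $\zeta=0$. We claim that $\zeta<\rho_J$ if no $O_j$ with $j\geq J$ occurs. Otherwise there is an $R$-path in $Z$ from the origin with $n=\lceil\rho_J\rceil$ points. It stays within distance $R\rho_J$ of the origin, and so it avoids $B(I_j,\rho_j)$ for $j\geq J$. For $j<J$ apply \eqref{Count} to a net of $I_j$ and the radius $2\rho_j$. We get
$$n\leq\sum_{j<J}6\rho_j\Bigl(1+\frac{20Rn}{\ell_{j+1}}\Bigr)\leq\frac{\rho_J}3+\frac n3,$$
which is false. It follows that $\zeta^d\leq\sum_j\rho_{j+1}^d1_{O_j}$. Since $5R\rho_j\rho_{j+1}=5R\ell_j^{25/8}\leq\ell_j^4$, we conclude that
$$\E\zeta^d\leq\sum_j\rho_{j+1}^d(5R\rho_j)^{d+1}p_j\leq\sum_j\bar p_j\leq c_1\e,$$
which finishes the proof.
$\Cox$

\bigskip
Let $M$ be an $\e$-perturbation of $f$ of range $R$, and let $(U_z)_{z\in\Z^{d+1}}$ be independent and uniform on $[0,1]$. We realize the update at $z$ as a fixed function of $U_z$ and of the previous states within distance $R$, chosen so that it agrees with $f$ whenever $U_z>\e$. A history which follows this update is said to be {\em driven by $U$}. Let $N$ be the union of $\{z:U_z\leq\e\}$ and an independent Bernoulli set $\tilde N$ of density $\e$, which will only be used for corruptions. Let $Z$ and $\zeta$ be as in Lemma \ref{Islands}. Finally, let $g$ be Haar distributed and independent of $(U,\tilde N)$. We extend $\xi^{g,s}$ to $\Z^{d+1}$ by repeating it in every sheet.

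Let $\eta^{[t_0]}$ agree with $\xi^{g,s}$ up to time $t_0$ and be driven by $U$ afterwards. Its faults lie in $N$. By Lemma \ref{Islands} and Theorem \ref{Stability}, applied in every sheet, its errors lie in $Z$.

Suppose that two histories have all their errors in $Z$ and are both driven by $U$ after time $t_0$. If they differ at a point with time $t>t_0$, they also differ at time $t-1$ within distance $R$. Each point where they differ is an error of one of them. Therefore
\begin{equation}\label{Disagree}
\begin{split}
&\text{a disagreement at $(x,t)$, $t\geq t_0$, is the starting point}\\
&\text{of an $R$-path in $Z$ with $t-t_0+1$ points.}
\end{split}
\end{equation}
In particular $\eta^{[t_0]}(0)$ is the same for all $t_0\leq-\zeta$. So almost surely the pointwise limit
$$\eta=\lim_{t_0\to-\infty}\eta^{[t_0]}$$
exists. It is driven by $U$ at all times, and its errors lie in $Z$. We denote the law of $\eta_0$ by $\mu[s]$, and the bias of its density by
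$$e(s)=\mu[s](\psi)-\int_0^1s(\o,0)\,d\o.$$

\begin{prop}\label{States}
For small $\e$ the following holds for all signals.
\begin{enumerate}
\item $\mu[s]\in\text{\rm ex}\,\PP_\theta(\O)$ and $M\mu[s]=\mu[\t s]$.
\item If $s_n(\cdot,t)\to s(\cdot,t)$ in $L^1$ for every $t$, then $\mu[s_n]\to\mu[s]$.
\item If $\mu[s]=\mu[\tilde s]$, then $s(\cdot,0)=\tilde s(\cdot,0)$ almost everywhere.
\item $|e(s)|\leq c_2\e$ and $|e(s)-e(\tilde s)|\leq c_2\e\|s-\tilde s\|$.
\item If $\nu$ is an $\e$-corruption of $\mu[s]$, then $M^t\nu-\mu[\t^ts]\to0$ on local functions.
\end{enumerate}
\end{prop}

\textbf{Proof: }\textbf{Part 1: }Let $\Z^d$ act on $\G$ by adding the first two coordinates, and on $U$ by translation. The first action is ergodic because $\Z^2$ is dense in $\G$, and the second is mixing. So their product is ergodic, and so is its factor $\mu[s]$. Shifting $\eta$ by one unit of time amounts to shifting $U$ and replacing $s$ by $\t s$. Hence $\eta_1$ has the law $\mu[\t s]$. It also has the law $M\mu[s]$, because $\eta_0$ is independent of the $U_z$ at positive times.

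\textbf{Part 2: }Each $\o(g+x)$ is uniformly distributed. So part 3 of Proposition \ref{Reference} gives $\P(\xi^{g,s_n}(z)\neq\xi^{g,s}(z))\to0$ for every $z$. For fixed $t_0<0$, the value $\eta^{[t_0]}(x,0)$ depends on $U$ and on finitely many reference values, so it converges in probability as well. It differs from $\eta(x,0)$ with probability at most $\P(\zeta>|t_0|)$. This bound does not depend on the signal and tends to zero as $t_0\to-\infty$.

\textbf{Part 3: }Let $\e$ be so small that $\P(0\in Z)\leq c_1\e<1/2$. We first recover $g$ from $\eta_0$. Suppose that the digits $g_0,\dots,g_{k-1}$ have been found. In the sheet through the origin, pass $k$ times to the simulated history with $\k=r=0$. At time $0$ the result is a configuration $\s^{(k)}$, whose values are local functions of $\eta_0$ determined by these digits. The composed change of coordinates is
$$A(X,m)=\Bigl(Q^kX-\sum_{i<k}g_iQ^i,\ D^km\Bigr).$$
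Apply Lemma \ref{Renormalization} $k$ times to $\eta^{[t_0]}$, and then Theorem \ref{Stability}. The resulting history can only have errors in $\bigcup_lB(A^{-1}C_{k+l},\b_l)$, and $A$ maps this set into $\bigcup_lB(C_{k+l},\b_{k+l})$. Letting $t_0\to-\infty$, we see that $\s^{(k)}(X)$ has the address $g_k+X\bmod Q$ unless $A(X,0)\in Z$.

Take $X=(Qi,0)$ with $i=1,2,\dots$. By the ergodic theorem for $Z$, the points $A(X,0)$ belong to $Z$ with frequency $\P(0\in Z)$. So $g_k$ is the only address which occurs at these $X$ with lower frequency larger than $1/2$. This defines a Borel map $\hat g:\O\to\G$, independent of $s$, with $\hat g(\eta_0)=g$ almost surely.

Since $Z$ is independent of $g$, part 1 of Proposition \ref{Reference} now gives
$$\bigl|\mu[s](\psi\,|\,\hat g=g)-s(\o(g),0)\bigr|\leq\P(0\in Z)<1/2$$
for almost every $g$. As $s$ takes the values $0$ and $1$, the measure $\mu[s]$ determines $s(\cdot,0)$.

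\textbf{Part 4: }We have $e(s)=\E[\psi(\eta(0))-\psi(\xi^{g,s}(0))]$. Condition on $(U,\tilde N)$. The integrand vanishes if $\zeta=0$, which gives $|e(s)|\leq c_1\e$. Otherwise use $\eta(0)=\eta^{[-\zeta]}(0)$. The integrand is then a function, bounded by one and independent of $(g,s)$, of the reference values at no more than $(2R\zeta+1)^d+1\leq(4R\zeta)^d$ given points. Part 4 of Proposition \ref{Reference} yields
$$|e(s)-e(\tilde s)|\leq8c\,(4R)^d\,\E\zeta^d\,\|s-\tilde s\|.$$

\textbf{Part 5: }Realize the corruption with $\s=\eta_0$ and with the time-zero slice of $\tilde N$ as the Bernoulli set. Sample $\tilde\s$ from its conditional law given these two, using independent randomness. Let $\tilde\eta^{[t_0]}$ be defined like $\eta^{[t_0]}$, except that at time $0$ its values on $\tilde N$ are replaced by those of $\tilde\s$. Its faults still lie in $N$, so its errors lie in $Z$. As $t_0\to-\infty$ it converges to a history $\tilde\eta$ with $\tilde\eta_0=\tilde\s$, and $\tilde\eta_t$ has the law $M^t\nu$ for $t\geq0$. By \eqref{Disagree},
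$$\P\bigl(\tilde\eta(x,t)\neq\eta(x,t)\bigr)\leq\P(\zeta>t),$$
which tends to zero.
$\Cox$

\section{Invariant sets and their entropy}\label{Final}

It remains to write a given dynamical system into a signal, and to show that chaos cannot be obtained by any method in one dimension.

\bigskip
\textbf{Proof of Theorem \ref{Main}: }Choose $\e$ so small that Proposition \ref{States} holds and $c_2\e\leq\d/2$. Let $\phi_i:Y\to[0,1]$, $i\geq1$, be continuous functions which separate points. Consider the disjoint union of intervals
$$F(y)=\bigcup_{i\geq1}\bigl(2^{-i-1}\d,\ 2^{-i-1}\d\,(1+\phi_i(y))\bigr)\subset(0,\d/2).$$
The map $y\mapsto1_{F(y)}\in L^1$ is continuous and injective. For a continuous function $b:Y\to[0,1-\d/2]$ let $s_{b,y}(\cdot,t)$ be the indicator function of
$$F(T^ty)\cup\bigl(1-b(T^ty),1\bigr].$$
Then $\t s_{b,y}=s_{b,Ty}$. By parts 1--3 of Proposition \ref{States}, the map $y\mapsto\mu[s_{b,y}]$ is a continuous injection into $\text{ex}\,\PP_\theta(\O)$ which intertwines $T$ and $M$. Since $Y$ is compact, this proves part 1 of the theorem for every choice of $b$. Part 3 of the theorem is part 5 of the proposition.

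We choose $b$ so that part 2 holds. Writing $|F(y)|$ for the Lebesgue measure, we have
$$\mu[s_{b,y}](\psi)=|F(y)|+b(y)+e(s_{b,y}).$$
So we need a fixed point of the map which sends $b$ to the function
$$y\mapsto\phi(y)-|F(y)|-e(s_{b,y}).$$
This function is continuous by part 2 of the proposition. It takes values in $[0,1-\d/2]$, because $|F(y)|\leq\d/2$ and $|e|\leq\d/2$. Moreover $\|s_{b,y}-s_{\tilde b,y}\|\leq\|b-\tilde b\|_\infty$. By part 4 of the proposition the map is therefore a contraction of $C(Y,[0,1-\d/2])$. We take its fixed point $b$ and put $\mu_y=\mu[s_{b,y}]$.
$\Cox$

\bigskip
\textbf{Proof of Theorem \ref{OneD}: }We use two standard facts, see \cite{Wa82}, Chapters 4 and 8. The topological entropy of a continuous map of a compact metric space is the supremum of the entropies of its invariant probability measures. The entropy of such a measure is the limit of the entropies along any increasing sequence of finite partitions which generates the Borel sets.

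Let $\nu$ be a random element of $\PP_\theta(\O)$ whose law is invariant under $M$. Fix a local function $h$ with $|h|\leq1$ and a real number $b$. Consider the stationary processes
$$u_t=(M^t\nu)(h),\qquad Y_t=1_{\{u_t>b\}}.$$
Countably many sets of the form $\{\nu:\nu(h)>b\}$ generate the Borel sets, and entropy is subadditive under joins of partitions. So it suffices to show that the process $(Y_t)$ has entropy zero. Given $\nu$, let $\s$ be a configuration with law $\nu$. We write $H$ for Shannon entropy, $I$ for mutual information, and $Y_{<n}=(Y_0,\dots,Y_{n-1})$.

\textbf{Step 1: }An interval carries little information about $\nu$. Put $H_L=H(\s_{[1,L]})$ and $\bar H=\lim_LH_L/L$. Conditionally on $Y_{<n}$, the law of $\s$ is still translation-invariant. Hence
$$H_{kL}\leq H(Y_{<n})+kH(\s_{[1,L]}\,|\,Y_{<n})\leq n\log2+kH_L-kI(\s_{[1,L]};Y_{<n}).$$
Divide by $k$ and let $k\to\infty$. For every interval $\Lambda$ of length $L$ we obtain, uniformly in $n$,
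\begin{equation}\label{Info}
I(\s_\Lambda;Y_{<n})\leq H_L-L\bar H=o(L).
\end{equation}

\textbf{Step 2: }Observing $Y_t$ hardly changes the prediction of $u_t$. The functions $M^th$, $t<n$, are bounded by one and depend on a common interval $\Lambda$ of length $O(n)$. This is where the dimension enters. Since $u_t=\E[(M^th)(\s)\,|\,\nu]$, the difference
$$\Delta_t=\E[u_t\,|\,Y_{<t+1}]-\E[u_t\,|\,Y_{<t}]$$
is the difference of the expectations of $M^th$ under the two conditional laws of $\s_\Lambda$. Pinsker's inequality, the chain rule and \eqref{Info} give
$$\sum_{t<n}\E\Delta_t^2\leq2\sum_{t<n}I(\s_\Lambda;Y_t\,|\,Y_{<t})=2I(\s_\Lambda;Y_{<n})=o(n).$$

\textbf{Step 3: }The past determines $Y_0$. Extend the stationary process $(u_t,Y_t)$ to negative times, and put
$$u^+=\E[u_0\,|\,Y_t,\ t\leq0],\qquad u^-=\E[u_0\,|\,Y_t,\ t<0].$$
By stationarity and martingale convergence, $\E\Delta_t^2\to\E(u^+-u^-)^2$. So Step 2 shows that $u^+=u^-$ almost surely. By the definition of $Y_0$, almost surely $u^+>b$ on $\{Y_0=1\}$ and $u^+\leq b$ on $\{Y_0=0\}$. Hence $Y_0=1_{\{u^->b\}}$ is a function of $(Y_t)_{t<0}$, and the entropy $H(Y_0\,|\,Y_t,\ t<0)$ of the process vanishes.
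$\Cox$

\end{document}
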